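# The parallel complexity of log-concave sampling is Θ(√κ log d)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many rounds of polynomially many parallel queries are needed to sample from a smooth, strongly log-concave distribution on $\mathbb R^d$ with condition number $\kappa$. The best known bounds were $\Omega(\log d)$ and $O(\kappa\log\kappa\,\log d)$. We prove that the answer is $\Theta(\sqrt\kappa\log d)$ for $2\le\kappa\le d^{2/3-a}$, for any fixed $a>0$. This holds at every total variation accuracy between $0.99$ and $\exp(-\mathrm{poly}(d))$. The algorithm is a parallel-in-time waveform relaxation of the kind used by Wu and Zhou for diffusion equations, with momentum added across the sweeps.

## 1. Introduction

### The problem

Let $\mathcal V_{d,\kappa}$ be the set of $V\in C^2(\mathbb R^d)$ with $I\preceq\nabla^2V\preceq\kappa I$, $V(0)=0$ and $\nabla V(0)=0$. Throughout, $d\ge2$ and $\kappa\ge2$.

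In each round, a parallel sampler chooses a batch of points, using its random bits and all earlier answers. It then receives $(V,\nabla V)$ at these points. Its *depth* is the number of rounds and its *width* is the largest batch size. It has *error* at most $\varepsilon$ if, for every $V\in\mathcal V_{d,\kappa}$, its output is within total variation (TV) distance $\varepsilon$ of $\pi\propto e^{-V}$. We ask for the least depth achievable with polynomial width.

### Previous results

Shen and Lee [SL] obtained depth polylogarithmic in $d$ for Wasserstein error. Anari, Chewi and Vuong [ACV] obtained depth $\widetilde O(\kappa\log^2(d/\varepsilon))$ in TV. The best upper bound is due to Zhou and Sugiyama [ZS]. They achieve depth $O(\kappa\log\kappa\cdot\lambda)$ with width $O(\kappa^2d\varepsilon^{-2}\lambda)$, where $\lambda=\log(d\log(2\kappa)/\varepsilon^2)$.

The best lower bound at constant error is $\Omega(\log d)$, due to Dogariu [D] (November 2026). Its coefficient does not grow with $\kappa$. That paper asks "whether ill-conditioning forces the coefficient of $\log d$ needed for polynomial-width sampling to grow with $\kappa$ and, if so, at what rate". It also lists the optimal dependence on $\varepsilon$ as open.

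Square-root dependence on $\kappa$ is known in other models.

- It holds for underdamped Langevin dynamics in continuous time [Lu].
- It holds for sequential samplers whose cost is polynomial in $d$ [LL, CCLZ].
- A sequential lower bound $\Omega(\sqrt\kappa\log d)$ holds for Gaussians [CDLLN]. It says nothing about depth, since a Gaussian can be learned in one round of width $d$.

### New results

**Theorem 1 (upper bounds).** Let $0<\varepsilon\le1/2$. There are samplers with error at most $\varepsilon$ and

(a) depth $O(\sqrt\kappa\,\log(\kappa d/\varepsilon))$ and width $O(\kappa^2d\,\varepsilon^{-2}\log(\kappa d/\varepsilon))$;

(b) depth $O\big(\sqrt\kappa\,\log(\kappa+d+\log\frac1\varepsilon)\big)$ and width $O\big((\kappa+d+\log\frac1\varepsilon)^{14}\big)$.

The arithmetic work of each is polynomial in its width bound.

**Theorem 2 (lower bound).** There is an absolute constant $C$ such that every sampler with width $Q$ and error less than $1-1/d$ has depth at least
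$$\left\lfloor\frac{\sqrt\kappa}{260}\,\log\frac{d}{C\kappa^{3/2}\log(Qd)}\right\rfloor .$$
This holds even if $V$ is $C^\infty$ and each query returns all derivatives of $V$.

Theorems 1(b) and 2 give the following answer.

**Corollary.** Fix $a>0$, $p\ge1$ and $w>14p$. For large $d$, $2\le\kappa\le d^{2/3-a}$ and $\exp(-d^p)\le\varepsilon\le0.99$, the least depth of a sampler with width $d^w$ and error $\varepsilon$ is
$$\Theta(\sqrt\kappa\,\log d).$$
The implied constants depend only on $a,p,w$.

**A conflicting claim.** Zhou, Wang and Sugiyama [ZWS] state a depth lower bound $\widetilde\Omega(d)$ at error $c^d$, for a constant $c<1$. Theorem 1(b) contradicts it. As we read their argument, it shows that the output avoids a set of exponentially small target mass, except with probability $d^{-\omega(1)}$. That probability is taken over both the instance and the sampler's random bits. It can be much larger than the mass of the set, so no TV lower bound follows.

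### Method and credit

Wu and Zhou [WZ], building on Gander and Wu [GW], solve an evolution equation by iterating on the whole trajectory. Each sweep inverts a constant-coefficient time-stepping operator over the entire time window. The head–tail condition
$$u^{k+1}(0)=u_0+\theta\,(u^{k+1}-u^k)(T)$$
makes this operator circulant after an exponential rescaling, so the FFT inverts it. For nonlinear problems they freeze a time-averaged Jacobian. They give no convergence proof for that variant and report that it can diverge.

We keep their sweep and their head–tail condition. We replace the frozen Jacobian by a small scalar and add Nesterov momentum [Nes] across sweeps. In an exponentially weighted norm, the time derivative is monotone up to controllable terms, and the nonlinearity is the gradient of a convex function of the trajectory. This gives global convergence at the accelerated rate. Acceleration for a gradient plus a monotone operator is known in optimization [CLO, CW]. We give a direct proof that covers explicit time stepping and the head–tail term.

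Theorem 1(b) adds rejection sampling on path space, in the spirit of [BR, CCRZ].

The lower bound uses Nesterov's chain [Nes] with dead zones [WS], hidden directions [Nem], and a wall against distant queries [BJLLS]. A chain with a wall also appears in [ZWS]. The main difficulty is that the minimizer is known, so no linear term is available to stretch the chain. We stretch it instead by the entropic pressure of $d/2$ auxiliary coordinates.

### Results we use

Let $V\in\mathcal V_{d,\kappa}$ and $\rho_0=N(0,I/\kappa)$. Since $|x|^2/2\le V\le\kappa|x|^2/2$, we have $\rho_0\le\kappa^{d/2}\pi$. Hence $\mathrm{KL}(\rho_0\|\pi)\le\frac d2\log\kappa$.

- **(F1)** [VW] Let $0<h\le1/(4\kappa^2)$, $u_0\sim\rho_0$ and $u_{n+1}=u_n-h\nabla V(u_n)+\xi_n$, with independent $\xi_n\sim N(0,2hI)$. Then
$$\mathrm{KL}(\mathrm{law}(u_n)\|\pi)\le e^{-hn}\,\mathrm{KL}(\rho_0\|\pi)+8hd\kappa^2 .$$
- **(F2)** [CCSW] The proximal sampler of [LST] draws $X_0\sim\rho_0$, then $Y_n\sim N(X_n,hI)$, then $X_{n+1}\sim\pi_{Y_n}$, where $\pi_y(x)\propto e^{-V(x)-|x-y|^2/(2h)}$. It satisfies
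$$\mathrm{KL}(\mathrm{law}(X_n)\|\pi)\le(1+h)^{-2n}\,\mathrm{KL}(\rho_0\|\pi).$$
- **(F3)** Under a 1-strongly log-concave law, a 1-Lipschitz function exceeds its mean by $t$ with probability at most $e^{-t^2/2}$. If $v$ is uniform on the unit sphere of $\mathbb R^m$ and $x\neq0$, then $\Pr(|v\cdot x|\ge t|x|)\le2e^{-mt^2/2}$.

We also use that, for $h\le1/\kappa$, the map $x\mapsto x-h\nabla V(x)$ fixes $0$ and is $(1-h)$-Lipschitz.

## 2. Accelerated waveform relaxation

Let $0\le\alpha\le\beta$ with $\beta>0$. Let $f_0,\dots,f_{N-1}$ be $\alpha$-strongly convex with $\beta$-Lipschitz gradients. Given $u_0$ and arbitrary vectors $\xi_n$, we want to compute
$$u_{n+1}=u_n-h\nabla f_n(u_n)+\xi_n,\qquad 0\le n<N. \tag{1}$$
Assume $h\le1/(4\beta)$ and $T:=Nh\ge1/\beta$. Put
$$g_n=f_n-\tfrac\alpha2|\cdot|^2,\qquad \mu=\alpha+\frac1T,\qquad \tau=\frac16\sqrt{\frac\mu\beta}\le\frac14,\qquad\gamma=2\beta\tau .$$

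Fix $\theta\in[0,1/4]$. Start from the constant trajectories $x^0_n=z^0_n=u_0$. One sweep is
$$
\begin{aligned}
&y^k=(1-\tau)x^k+\tau z^k,\\
&\frac{z^{k+1}_{n+1}-z^{k+1}_n}{h}+\alpha z_n^{k+1}+\gamma(z^{k+1}_n-z^k_n)+\nabla g_n(y^k_n)=\frac{\xi_n}h\qquad(0\le n<N),\\
&z_0^{k+1}=u_0+\theta\,(z_N^{k+1}-z_N^k),\\
&x^{k+1}=(1-\tau)x^k+\tau z^{k+1}.
\end{aligned}\tag{2}
$$
It uses one round of $N$ gradient queries.

The linear system for $(z^{k+1}_1,\dots,z_N^{k+1})$ has matrix $I-\sigma S_\theta$. Here $\sigma=1-h(\alpha+\gamma)\in(0,1)$, and $S_\theta$ is the lower shift matrix with $\theta$ in its top right corner.

For $\theta>0$, conjugation by $\mathrm{diag}(\theta^{-(n-1)/N})$ turns $S_\theta$ into $\theta^{1/N}$ times the cyclic shift. The system is therefore invertible, and the FFT solves it as in [WZ].

For $\theta=0$ the system is triangular and is solved by a parallel prefix sum. In this case the iteration is *causal*: by induction, $z_n^k$ depends only on $u_0,\xi_0,\dots,\xi_{n-1}$.

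**Theorem 3.** Let $R=\max_n|u_n-u_0|$. Then
$$\max_{0\le n\le N}|z_n^k-u_n|\le5NR\,\exp\Big(-\frac k{12}\sqrt{\frac{\alpha+1/T}{\beta}}\Big).$$

In particular, even when $\alpha=0$, the $N$ gradient steps (1) are reproduced to accuracy $\eta R$ in $O(\sqrt N\log(N/\eta))$ rounds.

**Proof.** Let $q=1-1/(2N)$, so that $q^N\ge1/2$. On $(\mathbb R^d)^N$ use the inner product
$$\langle a,b\rangle=h\sum_{n=0}^{N-1}q^{n+1}\,a_n\cdot b_n,$$
with norm $\|\cdot\|$. Define
$$\Phi(x)=h\sum_{n=0}^{N-1}q^{n+1}\big[g_n(x_n)-g_n(u_n)-\nabla g_n(u_n)\cdot(x_n-u_n)\big].$$
For this inner product, $\Phi$ is convex and $\beta$-smooth, with minimum $\Phi(u)=0$. Its gradient at $y=y^k$ is $p_n=\nabla g_n(y_n)-\nabla g_n(u_n)$.

Write $e=z^{k+1}-u$, $e^-=z^k-u$, $\Delta=e-e^-$ and $(De)_n=(e_{n+1}-e_n)/h$. Subtracting (1) from (2) gives
$$De+\alpha e+\gamma\Delta+p=0,\qquad e_0=\theta(e_N-e_N^-). \tag{3}$$

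*Step 1: the convex part.* We have
$$x^{k+1}-y=\tau\Delta=(1-\tau)(x^k-y)+\tau(u-y)+\tau e .$$
Smoothness and convexity give the three standard inequalities
$$\Phi(x^{k+1})\le\Phi(y)+\langle p,x^{k+1}-y\rangle+\tfrac{\beta\tau^2}2\|\Delta\|^2,$$
$$\Phi(y)+\langle p,x^k-y\rangle\le\Phi(x^k),\qquad \Phi(y)+\langle p,u-y\rangle\le-\tfrac1{2\beta}\|p\|^2 .$$
Together they yield
$$\frac{\Phi(x^{k+1})}\tau\le(1-\tau)\frac{\Phi(x^k)}\tau+\langle p,e\rangle-\frac{\|p\|^2}{2\beta}+\frac{\beta\tau}2\|\Delta\|^2. \tag{4}$$

*Step 2: the time derivative.* Use the identity
$$2(e_{n+1}-e_n)\cdot e_n=|e_{n+1}|^2-|e_n|^2-|e_{n+1}-e_n|^2$$
and sum by parts. Since $q^n-q^{n+1}\ge hq^{n+1}/(2T)$, we obtain
$$\langle De,e\rangle\ge\tfrac14|e_N|^2-\tfrac12|e_0|^2+\frac{\|e\|^2}{4T}-\frac h2\|De\|^2. \tag{5}$$
By (3), $h\le1/(4\beta)$ and $\theta\le1/4$,
$$\frac h2\|De\|^2\le\frac{\alpha^2\|e\|^2+\gamma^2\|\Delta\|^2+\|p\|^2}{2\beta},\qquad \tfrac12|e_0|^2\le\frac{|e_N|^2+|e^-_N|^2}{16}. \tag{6}$$

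*Step 3: contraction.* Pairing (3) with $e$ gives
$$\langle p,e\rangle=-\langle De,e\rangle-\alpha\|e\|^2-\beta\tau\big(\|e\|^2-\|e^-\|^2+\|\Delta\|^2\big).$$
Insert this, (5) and (6) into (4). The terms in $\|p\|^2$ cancel. The coefficient of $\|\Delta\|^2$ is $2\beta\tau^2-\beta\tau/2\le0$. Also,
$$\alpha-\frac{\alpha^2}{2\beta}+\frac1{4T}\ge\frac\mu4\ge2\beta\tau^2 .$$
Therefore
$$\frac{\Phi(x^{k+1})}\tau+\beta\tau(1+2\tau)\|e\|^2+\frac3{16}|e_N|^2\le(1-\tau)\frac{\Phi(x^k)}\tau+\beta\tau\|e^-\|^2+\frac1{16}|e_N^-|^2 .$$
Define
$$E_k=\frac{\Phi(x^k)}\tau+\beta\tau(1+2\tau)\|z^k-u\|^2+\frac18|z_N^k-u_N|^2 .$$
Since $(1+2\tau)(1-\tau)\ge1$ and $(1-\tau)/8\ge1/16$, we have $E_{k+1}\le(1-\tau)E_k$.

Using $\beta T\ge1$,
$$E_0\le\beta TR^2\Big(\frac1{2\tau}+\frac{3\tau}2+\frac18\Big)\le\frac{\beta TR^2}\tau .$$
For every $0\le n\le N$ it follows that
$$|z_n^k-u_n|^2\le\frac{2E_k}{\beta\tau h}\le\frac{2N}{\tau^2}R^2e^{-\tau k}\le18N^2R^2e^{-\tau k},$$
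because $\tau^{-2}\le36\beta T\le9N$. ∎

## 3. Proof of Theorem 1(a)

Take $f_n=V$, $\alpha=1$, $\beta=\kappa$ and
$$h=\frac{\varepsilon^2}{16\kappa^2d},\qquad N=\Big\lceil\frac1h\log\frac{\kappa d}{\varepsilon^2}\Big\rceil .$$
Draw $u_0$ and $\xi_0,\dots,\xi_N$ as in (F1). Run $k$ sweeps of (2), for example with $\theta=1/4$. Output
$$X=z_N^k-h\nabla V(z_N^k)+\xi_N .$$

By (F1), $\mathrm{KL}(\mathrm{law}(u_{N+1})\|\pi)\le\varepsilon^2$. By Pinsker's inequality, $u_{N+1}$ has TV error at most $\varepsilon/\sqrt2$.

Condition on $u_0,\xi_0,\dots,\xi_{N-1}$. Then $X$ and $u_{N+1}$ are Gaussian with covariance $2hI$, and their means differ by at most $|z_N^k-u_N|$. So their conditional TV distance is at most $|z_N^k-u_N|/\sqrt{8h}$.

Finally, $R\le2|u_0|+\sum_{n<N}|\xi_n|$, so $\mathbb ER\le3N\sqrt d$. Theorem 3 gives
$$\mathrm{TV}(\mathrm{law}(X),\pi)\le\frac\varepsilon{\sqrt2}+\frac{15N^2\sqrt d}{\sqrt{8h}}\,e^{-k/(12\sqrt\kappa)}.$$
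This is at most $\varepsilon$ for some $k=O(\sqrt\kappa\log(\kappa d/\varepsilon))$. The depth is $k+1$ and the width is $N$. ∎

## 4. Proof of Theorem 1(b)

We compute the trajectory only to inverse-polynomial accuracy. We then use it as a rejection-sampling proposal for an entire run of the proximal sampler. Causality lets us write down the likelihood ratio.

Let $A$ be the least even integer with $A\ge C_1(\kappa+d+\log\frac1\varepsilon)$, where $C_1\ge30$ is a large absolute constant. Set
$$h=A^{-11},\qquad N=A^{12},\qquad s=A^{-7}.$$
Then $Nh=A$ and $Ns^2=A^{-2}$. We have not optimized these exponents. Below, $C$ denotes absolute constants that do not depend on $C_1$.

### One trial

Draw independently $X_0\sim\rho_0$ and standard Gaussian vectors $\zeta_n$, $\zeta_n'$ and $\zeta_{n,i}$, for $0\le n\le N$ and $1\le i<A$.

**1.** Put $u_0=X_0+\sqrt h\,\zeta_0$ and $\xi_n=\sqrt h(\zeta_n'+\zeta_{n+1})$. Run $k$ sweeps of (2) with $f_n=V$, $\alpha=1$, $\beta=\kappa$ and $\theta=0$. Choose $k=O(\sqrt\kappa\log A)$ so that
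$$60N\sqrt{A/h}\;e^{-k/(12\sqrt\kappa)}\le h .$$
Write $z_n=z_n^k$. In one more round, query $b_n=\nabla V(z_n)$.

**2.** Without queries, compute
$$Y_n=X_n+\sqrt h\,\zeta_n,\qquad c_n=Y_n-hb_n,\qquad X_{n+1}=c_n+\sqrt h\,\zeta'_n .$$

**3.** Let $B_n(x)=V(x)-V(c_n)-b_n\cdot(x-c_n)$, and let $\bar B_n$ be $B_n$ clipped to $[-s,s]$. In one round of value queries, compute
$$W_n=e^{-\bar B_n(X_{n+1})}\sum_{j=0}^{A-1}\prod_{i=1}^j\Big(1-e^{-\bar B_n(c_n+\sqrt h\zeta_{n,i})}\Big),\qquad W=\prod_{n=0}^{N-1}W_n .$$

**4.** Accept $X_N$ with probability $\min(W/2,1)$.

The sampler runs $A$ independent trials in parallel. It returns the accepted point of smallest trial index, or $0$ if there is none. Its depth is $k+2$ and its width is $O(A^{14})$.

### The tilted law

Let $\mathcal F_n$ be generated by $X_0$, by $\zeta_0,\dots,\zeta_n$, and by all $\zeta'_j,\zeta_{j,i}$ with $j<n$. By causality, $b_n$, $c_n$ and the function $B_n$ are $\mathcal F_n$-measurable. So, given $\mathcal F_n$, the point $X_{n+1}$ has law $G_n=N(c_n,hI)$. Completing the square gives the exact identity
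$$\pi_{Y_n}\propto e^{-B_n}G_n. \tag{7}$$

Put $Z_n=\int e^{-\bar B_n}dG_n\in[e^{-s},e^s]$ and
$$\Lambda=\prod_{n<N}e^{-\bar B_n(X_{n+1})}/Z_n .$$
Successive conditioning gives $\mathbb E\Lambda=1$. Let $\bar{\mathbb P}$ be the probability measure with density $\Lambda$. Under $\bar{\mathbb P}$, the conditional law of $X_{n+1}$ given $\mathcal F_n$ is $e^{-\bar B_n}G_n/Z_n$. The law of $X_0$, and the conditional law of each $\zeta_n$ given its past, are unchanged.

**Lemma 4.** Under $\bar{\mathbb P}$, the law of $X_N$ is within TV distance $CNe^{-A/2}$ of $\pi$.

*Proof.* Call time $n$ *good* if $\sqrt\kappa X_0$, $\zeta_0,\dots,\zeta_n$ and $\zeta_0',\dots,\zeta_{n-1}'$ all have norm at most $3\sqrt A$. By (F3), a standard Gaussian violates this bound with probability at most $e^{-2A}$. Each conditional density is tilted by a factor of at most $e^{2s}\le2$. So under $\bar{\mathbb P}$ all times are good, except with probability $CNe^{-2A}$.

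Suppose $n$ is good. Replace $\xi_j$ by $0$ for $j\ge n$. By causality this changes no $u_j$ or $z_j$ with $j\le n$. Now
$$|u_{j+1}|\le(1-h)|u_j|+6\sqrt{hA},$$
so $|u_j|\le6\sqrt{A/h}$ for all $j$. Theorem 3 and the choice of $k$ give $|z_j-u_j|\le h$ for $j\le n$. In particular $|b_n|\le7A^{3/2}/\sqrt h$.

We have $Y_0=u_0$ and $Y_{j+1}=Y_j-hb_j+\xi_j$. Hence
$$|Y_n-u_n|\le h\sum_{j<n}\kappa|z_j-u_j|\le A^2h .$$
It follows that $|c_n-z_n|\le8A^{3/2}\sqrt h$, and so $|\nabla V(c_n)-b_n|\le8A^{5/2}\sqrt h$. By convexity and smoothness, for every $\zeta$,
$$-8A^{5/2}h|\zeta|\le B_n(c_n+\sqrt h\zeta)\le8A^{5/2}h|\zeta|+\tfrac12Ah|\zeta|^2 .$$

For $|\zeta|\le3\sqrt A$ this gives $|B_n|\le A^4h=s$, so no clipping occurs. For all $\zeta$ it gives $e^{-B_n}\le e^{|\zeta|/A}$. By Cauchy–Schwarz, with $\zeta$ a standard Gaussian,
$$\int|e^{-B_n}-e^{-\bar B_n}|\,dG_n\le\mathbb E\big[(e^{|\zeta|/A}+2)\mathbf 1_{|\zeta|>3\sqrt A}\big]\le Ce^{-A}.$$
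By (7), at a good time the conditional law of $X_{n+1}$ is within $Ce^{-A}$ of $\pi_{Y_n}$.

Couple the process with the proximal sampler one step at a time. The two agree up to time $N$, except with probability $CNe^{-A}$. By (F2) and Pinsker's inequality, the proximal sampler has TV error at most $Ae^{-A/2}$ at time $N$. ∎

### The rejection step

Average over the auxiliary vectors $\zeta_{n,i}$. The sum in $W_n$ has mean
$$\sum_{j<A}(1-Z_n)^j=\frac{1-(1-Z_n)^A}{Z_n}.$$
Since $A$ is even, $0\le(1-Z_n)^A\le(2s)^A\le2^{-A}/N$. Therefore
$$\mathbb E[W_n\mid\mathcal F_n]\le1,\qquad(1-2^{-A})\Lambda\le\mathbb E\big[W\mid X_0,(\zeta_n),(\zeta_n')\big]\le\Lambda. \tag{8}$$

Each factor $1-e^{-\bar B_n}$ has absolute value at most $2s$. So $W_n>0$ and $|\log W_n|\le Cs$. By (8) and Jensen's inequality, $\mathbb E[\log W_n\mid\mathcal F_n]\le0$. Hoeffding's lemma, applied conditionally at each step, gives
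$$\mathbb E\,W^A\le e^{CA^2Ns^2}\le C,\qquad\text{and hence}\qquad\mathbb E[W\mathbf 1_{W>2}]\le C2^{-A}.$$
Together with (8), this shows that for every Borel set $F$,
$$\Big|\Pr(\text{accept},\ X_N\in F)-\tfrac12\bar{\mathbb P}(X_N\in F)\Big|\le C2^{-A}.$$

So a trial accepts with probability at least $1/3$. An accepted point is within $C2^{-A}$ of the law in Lemma 4. The total error is at most
$$CNe^{-A/2}+C2^{-A}+(2/3)^A,$$
which is at most $\varepsilon$ when $C_1$ is large. ∎

## 5. Proof of Theorem 2

Let $k$ be the integer in the statement. We may assume $k\ge1$. Set
$$L=\frac\kappa{4000},\qquad s=L^{-1/2},\qquad b=\kappa^{-1/4},\qquad\delta=\sqrt{512\log(Qd^3)} .$$
Note that $4s\le260/\sqrt\kappa$. If the constant $C$ in the theorem is large enough, the definition of $k$ implies that $d$ is large, that $k\le d/4$, and that
$$64\,\delta\,\kappa^{3/4}e^{2sk}\le\frac{\sqrt d}{100}. \tag{9}$$
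We show that every sampler of depth $k-1$ and width $Q$ has error at least $1-1/d$.

### The potential

Write $z=(w,x)\in\mathbb R^n\times\mathbb R^{d-n}$ with $n=\lfloor d/2\rfloor$. For orthonormal $v_1,\dots,v_k\in\mathbb R^{d-n}$, put
$$x_0=b\big(\sqrt{|w|^2+d}-\sqrt d\big),\qquad x_i=v_i\cdot x\quad(1\le i\le k),$$
$$\ell_i=x_i-x_{i+1}\quad(0\le i<k).$$

Fix a smooth function $\chi$ with $\chi=0$ on $(-\infty,0]$, $0\le\chi''\le1$, and $\chi''=1$ on $[1,\infty)$. Then $(t-1)_+\le\chi'(t)\le t_+$. Define the chain
$$H(z)=L\sum_{i=0}^{k-1}\chi(\ell_i-\delta).$$
Each $\ell_i$ is convex, and $\chi$ is convex and nondecreasing. So $H$ is convex.

The map $z\mapsto(\ell_i)_i$ is 2-Lipschitz and vanishes at $0$. Its only nonlinear part is $x_0$, which satisfies $0\preceq\nabla^2x_0\preceq I/\sqrt d$. Hence
$$0\le H\le2L|z|^2,\qquad|\nabla H|\le4L|z|,\qquad\nabla^2H\preceq L\big(4+2|z|/\sqrt d\big)I. \tag{10}$$

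We hide the chain from distant queries by taking a smoothed maximum with
$$P(z)=3L|z|^2-13Ld .$$
Let $\psi$ be the convolution of $t_+$ with a smooth even probability density that is supported in $[-1,1]$ and bounded by 1. Then $\psi\ge0$, $0\le\psi'\le1$, $0\le\psi''\le1$, and $\psi(t)=t_+$ for $|t|\ge1$. Define
$$U=H+Ld\;\psi\Big(\frac{P-H}{Ld}\Big),\qquad V(z)=\tfrac12|z|^2+U(z).$$
By (10),
$$U\ge H\ \text{everywhere},\qquad U=H\ \text{ if }|z|\le2\sqrt d,\qquad U=P\ \text{ if }|z|\ge4\sqrt d. \tag{11}$$

The Hessian is
$$\nabla^2U=(1-\psi')\nabla^2H+\psi'\,\nabla^2P+\frac{\psi''}{Ld}(\nabla P-\nabla H)^{\otimes2}\succeq0 .$$
For $|z|\le4\sqrt d$, (10) bounds it by $(12+1600)L\,I$. Elsewhere it equals $6LI$. Since $1+1612L\le\kappa$, and $U$ vanishes near $0$, we have $V\in\mathcal V_{d,\kappa}\cap C^\infty$.

We use the test set
$$S=\{z:\ |z|\le2\sqrt d,\ x_k\ge\delta\}.$$

### The target lies in $S$

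**Lemma 5.** For every choice of $v_1,\dots,v_k$, we have $\pi(S)\ge1-e^{-d/2}-e^{-\delta^2/2}$.

*Proof.* Let $V_0=\frac12|z|^2+H$ and $\pi_0\propto e^{-V_0}$. By (11), $V\ge V_0$, with equality on $S$. So $\pi(S)\ge\pi_0(S)$. All expectations in this proof are under $\pi_0$.

Put $m_i=\mathbb Ex_i$. Put $t_i=L\,\mathbb E\chi'(\ell_i-\delta)\ge0$ for $i<k$, and $t_k=0$. The derivative of $V_0$ in the direction $(0,v_i)$ has mean zero. This says that
$$t_{i-1}=t_i+m_i\qquad(1\le i\le k).$$
Since $\chi'(t)\ge t-1$ and $\delta\ge1$, we also have $t_i\ge L(m_i-m_{i+1}-2\delta)$ for $i<k$. In terms of $p_i=s(t_i+2L\delta)>0$, these relations read
$$m_i\le m_{i+1}+sp_i\quad(0\le i<k),\qquad p_{i-1}=p_i+sm_i\quad(1\le i\le k). \tag{12}$$

We claim that $m_k>2\delta$. Suppose not, and let $M_i=\max(m_{i+1},p_i)$. Then
$$M_{k-1}\le2\delta(s+1/s)\le64\,\delta\sqrt\kappa .$$
By (12), $m_i\le(1+s)M_i$ and $M_{i-1}\le(1+s+s^2)M_i\le e^{2s}M_i$. So both $m_0$ and $p_0$ are at most $64\delta\sqrt\kappa\,e^{2sk}$. Since $t_0\le\sqrt\kappa\,p_0$, inequality (9) gives
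$$\frac{m_0}b\le\frac{\sqrt d}{100},\qquad bt_0\le\frac{\sqrt d}{100}. \tag{13}$$

Let $r=\mathbb E|w|$. By Jensen's inequality, $m_0/b\ge\sqrt{r^2+d}-\sqrt d$. With (13) this gives $r\le0.15\sqrt d$.

Now integrate by parts against the vector field $w/|w|$, whose divergence is $(n-1)/|w|$. With Jensen's inequality,
$$\frac{n-1}r\le\mathbb E\frac{n-1}{|w|}=\mathbb E\Big[\frac w{|w|}\cdot\nabla_wV_0\Big]\le r+bt_0\le0.16\sqrt d .$$
Thus $n-1\le0.024\,d$, which is false. This proves the claim.

By (F3), $\pi_0(x_k<\delta)\le e^{-\delta^2/2}$. Moreover $\mathbb E|z|^2\le\mathbb E[z\cdot\nabla V_0]=d$, so (F3) gives $\pi_0(|z|>2\sqrt d)\le e^{-d/2}$. ∎

### The sampler misses $S$

**Lemma 6.** Let $(v_1,\dots,v_k)$ be a uniformly random orthonormal frame. A sampler of depth $k-1$ and width $Q$ outputs a point of $S$ with probability at most $1/(8d)$.

*Proof.* For $1\le j\le k$, build $V^{(j)}$ in the same way as $V$, but keep only the terms $i<j$ of $H$. Then $V^{(j)}$ depends only on $v_1,\dots,v_j$. It also satisfies (11), with the truncated chain in place of $H$.

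Call $z$ *$j$-safe* if $|z|>4\sqrt d$, or if $|x_i|<\delta/2$ for all $j\le i\le k$. Near a $j$-safe point, $V$ and $V^{(j)}$ coincide. In the first case both equal $\frac12|z|^2+P$. In the second case $\ell_i<\delta$ for all $i\ge j$, so the omitted terms vanish nearby. Hence all derivatives of $V$ and $V^{(j)}$ agree at such a point.

Fix the sampler's random bits. Consider the reference run in which round $j$ is answered using $V^{(j)}$. If necessary, extend the sampler arbitrarily to inconsistent transcripts. Treat its output as a single query in round $k$.

In this run, the queries of round $j$ depend only on $v_1,\dots,v_{j-1}$. Given these vectors, each $v_i$ with $i\ge j$ is uniform on the unit sphere of a subspace of dimension at least $d/4$. For a round-$j$ query with $|z|\le4\sqrt d$, (F3) gives
$$\Pr(|x_i|\ge\delta/2)\le2e^{-\delta^2/512}=\frac2{Qd^3}.$$
There are at most $k^2Q$ pairs of a query and an index $i$. So, except with probability $2k^2/d^3\le1/(8d)$, every query of every round $j$ is $j$-safe.

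On this event, induction on the rounds shows that the true run equals the reference run. Its output is $k$-safe and therefore lies outside $S$. Averaging over the random bits proves the lemma. ∎

By Lemma 6, there is a fixed frame for which the output lies in $S$ with probability at most $1/(8d)$. By Lemma 5, the TV error on that instance is at least
$$1-e^{-d/2}-e^{-\delta^2/2}-\frac1{8d}\ge1-\frac1d .$$
This proves Theorem 2. ∎

## 6. What remains open

We do not determine the depth when $\kappa\ge d^{2/3-o(1)}$. The classes $\mathcal V_{d,\kappa}$ increase with $\kappa$, so for $\kappa\ge d^{2/3}$ Theorem 2 still gives $\Omega((d/\log d)^{1/3})$ at polynomial width. We also do not determine the least width compatible with optimal depth, which is a separate question of [D].

## References

- [ACV] N. Anari, S. Chewi, T.-D. Vuong. Fast parallel sampling under isoperimetry. arXiv:2401.09016.
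- [BJLLS] S. Bubeck, Q. Jiang, Y. T. Lee, Y. Li, A. Sidford. Complexity of highly parallel non-smooth convex optimization. NeurIPS 2019.
- [BR] A. Beskos, G. O. Roberts. Exact simulation of diffusions. Ann. Appl. Probab. 15 (2005).
- [CCLZ] F. Chen, S. Chewi, J. Lu, M. S. Zhang. Accelerated high-accuracy sampling from a warm start via the proximal bouncy particle sampler. arXiv:2609.06905.
- [CCRZ] F. Chen, S. Chewi, A. Rakhlin, M. S. Zhang. Exact simulation of diffusions and improved algorithms for log-concave sampling. arXiv:2608.05022.
- [CCSW] Y. Chen, S. Chewi, A. Salim, A. Wibisono. Improved analysis for a proximal algorithm for sampling. COLT 2022.
- [CDLLN] S. Chewi, J. de Dios Pont, J. Li, C. Lu, S. Narayanan. Query lower bounds for log-concave sampling. J. ACM 71 (2024).
- [CLO] Y. Chen, G. Lan, Y. Ouyang. Accelerated schemes for a class of variational inequalities. Math. Program. 165 (2017).
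- [CW] L. Chen, J. Wei. Accelerated gradient and skew-symmetric splitting methods for a class of monotone operator equations. Preprint, 2023.
- [D] E. Dogariu. Sharp lower bounds for parallel log-concave sampling. arXiv:2611.15849.
- [GW] M. J. Gander, S.-L. Wu. Convergence analysis of a periodic-like waveform relaxation method for initial-value problems via the diagonalization technique. Numer. Math. 143 (2019), 489–527.
- [LL] J. Lu, Y. Luo. Windowed thinning and query complexity for the bouncy particle and Zigzag samplers. arXiv:2607.28413.
- [LST] Y. T. Lee, R. Shen, K. Tian. Structured logconcave sampling with a restricted Gaussian oracle. COLT 2021.
- [Lu] J. Lu. A sharp hypocoercive entropy decay estimate for underdamped Langevin dynamics. arXiv:2605.01933.
- [Nem] A. Nemirovski. On parallel complexity of nonsmooth convex optimization. J. Complexity 10 (1994).
- [Nes] Y. Nesterov. *Introductory Lectures on Convex Optimization*. Kluwer, 2004.
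- [SL] R. Shen, Y. T. Lee. The randomized midpoint method for log-concave sampling. NeurIPS 2019.
- [VW] S. Vempala, A. Wibisono. Rapid convergence of the unadjusted Langevin algorithm: isoperimetry suffices. NeurIPS 2019.
- [WS] B. Woodworth, N. Srebro. Tight complexity bounds for optimizing composite objectives. NeurIPS 2016.
- [WZ] S. Wu, Z. Zhou. A parallel-in-time algorithm for high-order BDF methods for diffusion and subdiffusion equations. arXiv:2007.13125.
- [ZS] H. Zhou, M. Sugiyama. Parallel simulation for log-concave sampling and score-based diffusion models. ICML 2025; arXiv:2412.07435.
- [ZWS] H. Zhou, B. Wang, M. Sugiyama. The adaptive complexity of parallelized log-concave sampling. ICLR 2025; arXiv:2408.13045.
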